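\documentclass[a4paper,10pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ee}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
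\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textbf{Polynomial Spectral Gap for the Critical Stochastic Quantization Equation on the 2-dimensional Torus}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the relaxation of the dynamic $\Phi^4_2$ model at and near its critical point. We prove that the spectral gap of the critical dynamics on a torus of size $L$ lies between two negative powers of $L$. As the critical point is approached from the disordered side, the gap stays above a negative power of the susceptibility, uniformly in the volume. We first couple any two boundary conditions so that the resulting fields differ by at most a deterministic constant. We then use an inequality of Ding, Song and Sun to control all boundary effects by a single effective coupling, and we show that this coupling is bounded on every scale. A recursion over boxes turns this into the bound on the gap.

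The argument also gives power law bounds on the critical correlations. It needs no exact solution, no self-duality and no smallness of the interaction.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\TT_L$ be the $2$-dimensional torus of size $L$. This paper is about the equation
\begin{equation}\label{eq:SQE}
\partial_t X=\Delta X-\mu X-\lambda :\!X^3\!:+\,h+\sqrt2\,\xi\qquad\text{in }\RR_+\times\TT_L,
\end{equation}
where $\lambda>0$, $\mu,h\in\RR$ and $\xi$ is space-time white noise. Wick powers are taken with respect to the free field of unit mass on the plane, so the counterterm depends neither on $L$ nor on $\mu$. The solution is reversible for the $\Phi^4_2$ measure
\begin{equation}\label{eq:measure}
\nu_{L,\mu,h}(\mathrm{d}\phi)\propto\exp\Big\{-\int_{\TT_L}\Big(\frac\lambda4:\!\phi^4\!:+\frac{\mu-1}{2}:\!\phi^2\!:-\,h\phi\Big)\Big\}\,\gamma_L(\mathrm{d}\phi),
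\end{equation}
where $\gamma_L$ is the centered Gaussian measure with covariance $(1-\Delta)^{-1}$. We write $\gap_L(\mu,h)$ for the spectral gap of its generator in $L^2(\nu_{L,\mu,h})$. The susceptibility and the critical point are
\[
\chi_L(\mu)=\frac1{L^2}\int\phi(1)^2\dd\nu_{L,\mu,0},\qquad \chi(\mu)=\sup_L\chi_L(\mu),\qquad \mu_c=\inf\{\mu:\chi(\mu)<\infty\}.
\]
It is known that $\mu_c$ is finite \cite{GJS75,BFS83b}.

Equation \eqref{eq:SQE} goes back to Parisi and Wu \cite{PW81}. It was solved by Da Prato and Debussche \cite{dPD03} and by Mourrat and Weber \cite{MW17}. Tsatsoulis and Weber \cite{TW18} proved that it mixes exponentially fast on each fixed torus, by a compactness argument which gives no information on the rate. The dependence of the rate on $L$ has since been understood on the disordered side of the critical point. Bauerschmidt and Dagallier \cite{BD24a} showed that the gap, and even the log-Sobolev constant, is bounded below uniformly in $L$ when $\mu>\mu_c$. In \cite{BDW25} this was used to prove ergodicity on the plane. Dynamical proofs at large mass or weak coupling, which also cover other models, are given in \cite{KT22,DHYZ25,DG26}. At low temperature the gap is exponentially small, see \cite{CGW22} for dimension three. Near $\mu_c$ the relaxation time is expected to grow like a power of the correlation length. However, the bound provided by \cite{BD24a} is exponential in $\chi$, and to our knowledge no polynomial bound was known at $\mu_c$.

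Our aim is to prove such a bound. Theorem \ref{thm:main} states that for some $z<\infty$
\[
\gap_L(\mu,h)\ge c\,\big(L\wedge\chi(\mu)\big)^{-z}\qquad\text{for all }L,\ h\text{ and }\mu_c\le\mu\le\mu_c+1 .
\]
Together with bounds on the critical susceptibility this gives (Corollary \ref{cor:main})
\[
cL^{-z}\le\gap_L(\mu_c,0)\le CL^{-1},\qquad\quad c\,\chi(\mu)^{-z}\le\inf_L\gap_L(\mu,0)\le\chi(\mu)^{-1}.
\]
We also show that the critical two-point function decays at least like a power of the distance (Proposition \ref{prop:critical}).

The closest earlier result is the theorem of Lubetzky and Sly \cite{LS12} on the critical planar Ising model, and we follow them in losing a constant factor per scale in a block dynamics. Their input is the crossing estimate of \cite{DHN11}, which comes from the integrable structure of that model. Polynomial bounds are also known for the Ising model in dimensions five and higher \cite{BD24b}, where they rest on mean-field behavior. Neither input is available here. There is a theory of crossing probabilities without self-duality \cite{DT20,GKP24}, but it uses that an open circuit creates the maximal boundary condition. This is false for a field with unbounded values.

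We replace this property by a comparison up to constants. For two sets we define an effective Ising coupling $J$ between them. The inequality of Ding, Song and Sun \cite{DSS23} implies that $J$ is subadditive and is largest in zero external field. We combine this with a static form of coming down from infinity (Theorem \ref{thm:down}). The outcome is that the coupling between two open circuits is at least a fixed fraction of the coupling between the strongest boundary conditions (Proposition \ref{prop:circuit}). Open circuits exist with positive probability on every scale on which the susceptibility grows. A large coupling on such a scale would therefore produce long range order. On the other hand, a long run of scales without growth produces exponential decay. Hence $J$ is bounded on all scales when $\mu>\mu_c$.

Several ingredients are borrowed. Stochastic localization is due to Eldan \cite{El13}. Its combination with \cite{DSS23} appears in \cite{BD24a,BD24b,CE22}, and its use for Lipschitz transport in \cite{MS24}. The random cluster representation is that of \cite{LO24,GPPS25}. The boundary value left by a circuit is a crude version of the height gap of \cite{SS09}, and the advantage of a cubic lattice for arguments of this type was exploited in \cite{La22}. Regular scales and reflections are used as in \cite{AD21,DP25}, and Proposition \ref{prop:decay} is a block version of the Simon--Lieb inequality \cite{Si80,Li80}.

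The exponent $z$ is not explicit, and we do not identify the dynamical critical exponent. The proof needs a quartic interaction because of \cite{DSS23}, and it needs two dimensions because it uses circuits.

\subsection{Outline}

Section \ref{s:prelim} introduces a lattice approximation and collects correlation inequalities. In Section \ref{s:down} we construct the coupling with bounded difference. Section \ref{s:coupling} defines the effective coupling and relates it to open circuits and to block dynamics. In Section \ref{s:crossing} we bound it on all scales. Section \ref{s:gap} contains the main results. The ultraviolet estimates are proved in Appendices \ref{app:A} and \ref{app:B}.

\subsection{Notation}

A \emph{scale} is a number in $\{1,2,4,\ldots\}$. To keep the geometry simple, $L$ is always a scale. Distances are measured in the maximum norm. We write $B_r(x)$ for the square of side $2r$ centered at $x$, and $B_r=B_r(0)$.

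We fix $\lambda$ and assume $|\mu-\mu_c|\le1$. Constants $c,C>0$ depend only on $\lambda$ and may change from line to line. Statements about the lattice hold for all sufficiently small mesh sizes $\ee$. How small $\ee$ must be may depend on $\mu$, on $L$ and on an upper bound for the scales involved, but the constants do not. The symbol $o(1)$ refers to $\ee\to0$ with these data fixed, uniformly over domains and external fields. Finally we set
\[
H=\ee^{-12},\qquad K_*=\ee^{-9}.
\]
An external field of size $H$ plays the role of an infinite boundary condition.

\section{Preliminaries}\label{s:prelim}

In this section we describe the approximation of \eqref{eq:measure} on which all estimates are carried out, and we list the inequalities it satisfies.

\subsection{Finite Dimensional Approximations}

Let $\ee$ be a negative power of $2$ and tile the plane by the squares of the grid $2\ee\ZZ^2$. In each tile put four vertices, halfway between the center and the midpoints of the sides, and join them in a cycle. Join also each vertex to its mirror image in the nearest side. This is the square-octagon lattice. It is planar and vertex transitive, it has the symmetries of the grid, and \emph{every vertex has degree three}. The last property is used only in Proposition \ref{prop:circuit}. Subsets of the plane or the torus are identified with the vertices they contain.

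We set
\[
\langle f,g\rangle=\ee^2\sum_xf_xg_x,\qquad(\Delta f)_x=2\ee^{-2}\sum_{y\sim x}(f_y-f_x),
\]
and take kernels and gradients with respect to this inner product. A tile has twice the resistance of an edge, so the random walk generated by $\Delta$ converges to the Brownian motion generated by the continuum Laplacian. We use the standard heat kernel estimates on a periodic graph, in particular $p_u(x,y)\le C/u$ and the local limit theorem. Let $c_\ee\le C\log\ee^{-1}$ be the diagonal of $(1-\Delta)^{-1}$ on the infinite lattice.

A \emph{domain} is a finite set $D$ of vertices of the plane or of a torus, and $\Delta_D$ is the Laplacian with zero values outside $D$. For $g\in\RR^D$ we define
\[
\nu_{D,g}(\mathrm{d}\phi)=\frac1{Z_D(g)}\exp\Big\{\tfrac12\langle\phi,\Delta_D\phi\rangle-\langle v(\phi),1\rangle+\langle g,\phi\rangle\Big\}\dd\phi,\quad
v(\phi)=\tfrac\lambda4\phi^4+\tfrac12(\mu-3\lambda c_\ee)\phi^2 .
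\]
This is a ferromagnet with a factor $e^{2\phi_x\phi_y}$ for each edge and single-site measure $\mathsf p(\mathrm{d}\phi)=e^{-3\phi^2-\ee^2v(\phi)}\dd\phi$. We omit $g$ when it vanishes, and we write $M_A=\langle\phi,\one_A\rangle$. Given the values $\zeta$ of $\phi$ on $\Sigma\subset D$, the remaining values have law $\nu_{D\setminus\Sigma,\,g+b[\zeta]}$, where
\[
b[\zeta]_x=2\ee^{-2}\sum_{y\in\Sigma,\ y\sim x}\zeta_y .
\]
We put $b_\Sigma=b[\one_\Sigma]$ and note that $K_*b_\Sigma\le H$.

\begin{proposition}\label{prop:UV}
\begin{enumerate}[i.]
\item For constant $h$, the finite dimensional distributions of $\nu_{\TT_L,h}$ and their moments converge to those of $\nu_{L,\mu,h}$. In particular $\chi_L^\ee:=L^{-2}\nu_{\TT_L}(M_{\TT_L}^2)\to\chi_L(\mu)$.
\item For every $D$ and $g\ge0$ we have $\nu_{D,g}(\phi_x)\le C(1+\|g\|_\infty)^{1/3}$. If $A$ is a union of unit squares, with area $|A|$, then $\nu_D(M_A^2)\le C|A|^2$.
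\end{enumerate}
\end{proposition}

\begin{proof} See Appendix \ref{app:A}. \end{proof}

For fixed $D$ and $t\ge0$, let $m_t(g)$ be the mean of $\phi$ in the model with mass $\mu+t$ and field $g$. Let $G_t$ be the covariance of this model at $g=0$, and let $\sR_t=(t-\Delta_D)^{-1}$.

\begin{proposition}\label{prop:skeleton}
There is a constant $T_0$ such that for every domain, every $t\ge T_0$ and every $f\ge0$
\[
\sR_{2t}f\le G_tf\le\sR_tf+C\,\frac{\log t}{t}\,\|\sR_tf\|_\infty .
\]
\end{proposition}

\begin{proof} See Appendix \ref{app:B}. \end{proof}

\subsection{Correlation Inequalities}

We use the following facts, which hold on every finite graph. The first three are classical, see \cite{Si74,Gi70,Le74}.

\begin{itemize}
\item \emph{FKG.} Increasing functions are positively correlated under $\nu_{D,g}$, for every $g$.
\item \emph{Griffiths.} Consider products $\prod_xF_x(\phi_x)$ in which each $F_x$ is even or odd, and is non-negative and non-decreasing on $[0,\infty)$. If the single-site measures are even and the exponent is a sum of such products, then any two such products are positively correlated. In particular, for $g\ge0$ all moments increase with $D$ and $g$, and decrease with the mass.
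\item \emph{Lebowitz.} $\nu_D(M_A^4)\le3\nu_D(M_A^2)^2$.
\item \emph{Ding--Song--Sun} \cite[Theorem 1.1, Corollary 1.3]{DSS23}. The covariance of two spins in an arbitrary external field is at most their covariance in zero field. Moreover, for arbitrary $g$ and $f\ge0$,
\begin{equation}\label{eq:DSS}
0\le m_t(g+f)-m_t(g)\le 2m_t(f/2)\le G_tf .
\end{equation}
\end{itemize}

The last item is proved for Ising ferromagnets. It passes to $\nu_{D,g}$ by the approximation of Simon and Griffiths \cite{SG73}, as in \cite{BD24a}, and for the same reason it remains true if some $\pm1$ spins are coupled ferromagnetically to $\phi$. Combined with Proposition \ref{prop:UV} it gives, for $D\subset\TT_L$, arbitrary $g$ and $|f|\le H$,
\begin{equation}\label{eq:crude}
\nu_{D,g}\big(\|\phi-m_0(g)\|_\infty^2\big)\le CL^4\ee^{-4},\qquad \|m_0(g+f)-m_0(g)\|_\infty\le C\ee^{-4}.
\end{equation}
For the first bound, sum $\Var(\phi_x)\le\ee^{-2}\chi_L^\ee\le CL^2\ee^{-2}$ over $x$. On a domain which is symmetric about a grid line, $\nu_D$ is also reflection positive.

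\begin{lemma}\label{lem:reflect}
Let the planar domain $D$ be invariant under the reflection $\theta$ in a grid line, and let $D_-$ and $D_+$ be its two halves.
\begin{enumerate}[i.]
\item $\nu_D(M_D^2)\le2\nu_{D_-}(M_{D_-}^2)+4\nu_D(M_{D_-}M_{D_+})$.
\item If $f,g\ge0$ are supported in $D_-$, then $Z_D(f+\theta g)\le Z_D(f+g)$ and $Z_D(f-\theta g)\ge Z_D(f-g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As in \cite{MM77}, put $\phi^\pm_x=(\phi_x\pm\phi_{\theta x})/\sqrt2$ for $x\in D_-$. An edge in $D_-$ and its image contribute $2(\phi^+_x\phi^+_y+\phi^-_x\phi^-_y)$ to the exponent. An edge crossing the line contributes $(\phi_x^+)^2-(\phi_x^-)^2$. The only term involving both fields is $-\frac34\lambda\ee^2(\phi_x^+\phi_x^-)^2$. Given the absolute values, the signs of $\phi^+$ and $\phi^-$ are therefore independent Ising ferromagnets.

Replacing $g$ by $\theta g$ changes the sign of $g$ in the field acting on $\phi^-$ and leaves the field acting on $\phi^+$ unchanged. An Ising partition function is at least as large in the field $f+g$ as in the field $f-g$. This gives ii.

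Claim i.\ is equivalent to $\nu_D(\langle\phi^-,1\rangle^2)\le\nu_{D_-}(M_{D_-}^2)$. If the crossing edges are removed, this is an equality, and the law of $(|\phi^+|,-|\phi^-|)$ satisfies the FKG lattice condition by Griffiths' inequality. Restoring the edges multiplies this law by an increasing function. The conditional expectation of $\langle\phi^-,1\rangle^2$ is a decreasing function of the same variables, and the claim follows.
\end{proof}

\subsection{The Random Cluster Representation}

Let $g\ge0$. We add a ghost vertex $\gh$ with $a_\gh=1$, set $j_{x\gh}=\ee^2g_x$, and set $j_{xy}=2$ on the edges of $D$. The measure $\bP_{D,g}$ on absolute values $a\in(0,\infty)^D$ and edge configurations $\omega$ has weight
\[
2^{\#\text{clusters}}\prod_{xy\text{ open}}2\sinh(j_{xy}a_xa_y)\prod_{xy\text{ closed}}e^{-j_{xy}a_xa_y}\prod_{x\in D}\mathsf p(\mathrm{d}a_x).
\]
Give independent symmetric signs to the clusters not containing $\gh$. If the cluster of $\gh$ gets the sign $\pm$, the resulting field has law $\nu_{D,\pm g}$. We write $A\lra B$ if an open path joins $A$ to $B$, and we call $\ee^2\sum_{x\in A}a_x$ the \emph{mass} of $A$.

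The density of $a$ is an Ising partition function with couplings $j_{xy}a_xa_y$, and given $a$ the edges form an FK-Ising model. Griffiths' inequality shows that this density is log-supermodular and that it is multiplied by an increasing function when couplings are increased. This has two consequences, for arbitrary single-site measures (see \cite{LO24,GPPS25}).
\begin{itemize}
\item Increasing functions of $(a,\omega)$ are positively correlated.
\item The law of $(a,\omega)$ decreases stochastically when an edge is removed, when an identification of signs is undone, or when an increasing function of $a$ is dropped from the weight.
\end{itemize}
We refer to the second property as \emph{comparison}. By the configuration outside a set $A$ we mean the values $a_x$, $x\notin A$, and the edges with no endpoint in $A$. By comparison, the law in $A$ given this configuration dominates $\bP_A$.

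\section{Coming Down from Infinity}\label{s:down}

In this section we show that changing the external field, even by a huge amount, changes $\phi$ by at most a constant at distance one from the change. It is essential that this constant is deterministic, since it will be used simultaneously along curves of arbitrary length.

\subsection{Stochastic Localization}\label{s:loc}

We recall the following facts from \cite{El13,CE22}. Let $\phi\sim\nu_{D,g}$ and $y_t=t\phi+W_t$, where $W$ is an independent standard Brownian motion for $\langle\cdot,\cdot\rangle$. Given $(y_s)_{s\le t}$, the field $\phi$ follows the model with mass $\mu+t$ and field $g+y_t$. Moreover
\begin{equation}\label{eq:loc}
\mathrm{d}y_t=m_t(g+y_t)\dd t+\mathrm{d}\tilde W_t,\qquad y_t/t\to\phi,
\end{equation}
for another standard Brownian motion $\tilde W$. The drift is Lipschitz by \eqref{eq:DSS}. If $\Var_t$ and $\Cov_t$ refer to the conditional law, then
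\begin{equation}\label{eq:locvar}
\frac{\mathrm{d}}{\mathrm{d}t}\,\EE\Var_tF=-\EE\|\Cov_t(F,\phi)\|_{L^2}^2 .
\end{equation}

\subsection{A priori Estimates}

\begin{lemma}\label{lem:halve}
There is a constant $K_0$ such that the following holds for $K\ge K_0$. Let $D$ be a domain, $g\in\RR^D$, and $b=b[\zeta]$ for boundary values $0\le\zeta\le K$. Then $\phi\sim\nu_{D,g}$ and $\phi'\sim\nu_{D,g+b}$ can be coupled so that almost surely
\begin{equation}\label{eq:halve}
0\le\phi'-\phi\le2\psi+K/4,\qquad\text{where }\psi=\sR_Kb .
\end{equation}
\end{lemma}

\begin{proof}
The function $\psi$ solves $(K-\Delta)\psi=0$ with boundary values $\zeta$, so $0\le\psi\le K$. Consider the Markov chain which, from $\phi$, forms $y_K=K\phi+W_K$, runs \eqref{eq:loc} from time $K$ on, and moves to $\lim y_t/t$. It is reversible for $\nu_{D,g}$ and has a positive transition density, so it converges in law from every starting point. We run the chains for $g$ and for $g+b$ with the same noises and from the same point. It suffices to show that if $0\le\phi'-\phi\le3K$ before a step, then \eqref{eq:halve} holds after it.

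Let $e_t=y'_t-y_t$, so that $0\le e_K\le3K^2$. By \eqref{eq:DSS}, $e_t$ is non-decreasing and
\[
\dot e_t\le G_tb+2m_t(e_t/2),\qquad\dot e_t\le G_t(b+e_t).
\]
We use the first bound on $[K,40K]$. By Propositions \ref{prop:UV} and \ref{prop:skeleton},
\[
\dot e_t\le\psi+C\log K+C(1+\|e_t\|_\infty)^{1/3}.
\]
Hence $\|e_t\|_\infty\le CK^2$ on this interval, and $e_{40K}\le3K^2+39K(\psi+CK^{2/3})$. Put $u_t=\sR_t(b+e_t)$. The resolvent identity gives $39K\,\sR_{40K}\psi\le\psi$, and $\sR_t1\le1/t$. Therefore
\[
u_{40K}\le2\psi+\tfrac3{40}K+CK^{2/3}.
\]
For $t\ge40K$ we use the second bound and Proposition \ref{prop:skeleton}, and obtain
\[
\dot u_t=\sR_t(\dot e_t-u_t)\le C\,\frac{\log t}{t^2}\,\|u_t\|_\infty .
\]
It follows that $u_t\le u_{40K}+C\log K$ for all $t\ge 40K$. Since $t\sR_t$ converges to the identity, $u_t$ converges to the new value of $\phi'-\phi$. This proves \eqref{eq:halve} if $K_0$ is large.
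\end{proof}

\begin{theorem}\label{thm:down}
Let $D$ be a domain, $g\in\RR^D$ and $0\le f\le2H$. There is a coupling of $\phi\sim\nu_{D,g}$ and $\phi'\sim\nu_{D,g+f}$ such that almost surely $\phi\le\phi'$, and $\phi'_x-\phi_x\le K_0$ for every $x$ at distance at least $1$ from $\supp f$.
\end{theorem}

\begin{proof}
Run the two lattice Langevin equations with the same noise and the same initial condition. For $w\ge0$ we have
\[
v'(\phi+w)-v'(\phi)\ge\tfrac\lambda4w^3-Cw\log\ee^{-1}.
\]
By the maximum principle the difference of the solutions stays in $[0,C\ee^{-4}]$. Letting time go to infinity gives a coupling of the two measures with this bound.

Now suppose that we have an ordered coupling with $\phi'-\phi\le K$ at distance more than $d$ from $\supp f$, where $K\ge K_0$. Let $D'$ be the set of vertices of $D$ at distance more than $d+2\ee$ from $\supp f$. Resample both fields in $D'$, given their values outside, using Lemma \ref{lem:halve}. Here $\psi_x\le K\,\EE_xe^{-K\tau}$, where $\tau$ is the time at which the random walk hits $D\setminus D'$. Thus $\psi\le K/8$ at distance $C(K^{-1/2}+\ee)$ from $D\setminus D'$. So we may replace $K$ by $K/2$ at the cost of increasing $d$ by $C(K^{-1/2}+\ee)$.

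After $O(\log\ee^{-1})$ steps the bound is at most $K_0$, and $d\le CK_0^{-1/2}+C\ee\log\ee^{-1}$. This is less than $1$ if $K_0$ was chosen large enough.
\end{proof}

\section{The Effective Coupling}\label{s:coupling}

We now introduce the quantity which controls the influence of one region on another. We bound it in terms of open circuits, and then show that it governs the block dynamics.

\subsection{Basic Properties}

For $f,g\ge0$ and an arbitrary field $g_0$ let
\[
J_D(f,g\,|\,g_0)=\frac14\log\frac{Z_D(g_0+f+g)\,Z_D(g_0-f-g)}{Z_D(g_0+f-g)\,Z_D(g_0-f+g)},\qquad J_D(f,g)=J_D(f,g\,|\,0).
\]
For sets we abbreviate $J_D(A,B)=J_D(H\one_A,H\one_B)$.

\begin{lemma}\label{lem:J}
\begin{enumerate}[i.]
\item $0\le J_D(f,g\,|\,g_0)\le J_D(f,g)$, and $J_D(f,g)$ is non-decreasing in $D$, $f$ and $g$.
\item $J_D(f+f',g)\le J_D(f,g)+J_D(f',g)$. Likewise, $f\mapsto\nu_{D,f}(M_A)$ is subadditive on $f\ge0$.
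\item In the setting of Lemma \ref{lem:reflect}.ii, $J_D(f,\theta g)\le J_D(f,g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add two spins $\sigma,\sigma'\in\{\pm1\}$ and the term $\sigma\langle f,\phi\rangle+\sigma'\langle g,\phi\rangle$ to the exponent. In the field $g_0$ the law of $(\sigma,\sigma')$ is proportional to $\exp(J\sigma\sigma'+u\sigma+u'\sigma')$, where $J=J_D(f,g\,|\,g_0)$ and $u,u'\in\RR$. If we add the fields $-u$ and $-u'$ at the two new spins, their covariance becomes $\tanh J$. With no external field at all it is $\tanh J_D(f,g)$. So i.\ follows from the FKG, Ding--Song--Sun and Griffiths inequalities.

For ii.\ use i.\ and the identity
\[
J_D(f+f',g)=J_D(f,g\,|\,f')+J_D(f',g\,|-f).
\]
The statement on $M_A$ follows because
\begin{equation}\label{eq:lin}
J_D(f,\eta\one_A)=\eta\,\nu_{D,f}(M_A)+o(\eta)\qquad\text{as }\eta\downarrow0 .
\end{equation}
Finally $J_D(f,g)=\frac12\log\big(Z_D(f+g)/Z_D(f-g)\big)$, so iii.\ is Lemma \ref{lem:reflect}.ii.
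\end{proof}

By the next lemma, a source of any strength can be replaced by the boundary value $1$ on any curve around it, at the cost of a constant factor.

\begin{lemma}\label{lem:cut}
Let $\Sigma\subset D$ and $0\le f,g\le H$, with $f$ supported in $\Sigma$ and $g$ in $D\setminus\Sigma$. Assume that the vertices of $\Sigma$ with a neighbor in $D\setminus\Sigma$ are at distance at least $1$ from $\supp(f+g)$. Then
\[
J_D(f,g)\le K_0\,J_{D\setminus\Sigma}(b_\Sigma,g).
\]
\end{lemma}

\begin{proof}
For $\zeta\in\RR^\Sigma$ let
\[
F(\zeta)=\log\frac{Z_{D\setminus\Sigma}(b[\zeta]+g)}{Z_{D\setminus\Sigma}(b[\zeta]-g)} .
\]
This is an increasing function of the values at the vertices named in the statement. We have
\[
\frac{Z_D(f-g)}{Z_D(f+g)}=\nu_{D,f+g}(e^{-F}),\qquad\frac{Z_D(-f+g)}{Z_D(-f-g)}=\nu_{D,-f-g}(e^{F}).
\]
Jensen's inequality gives $4J_D(f,g)\le\nu_{D,f+g}(F)-\nu_{D,-f-g}(F)$. By Theorem \ref{thm:down} the right hand side is at most $\sup_\zeta\big(F(\zeta+K_0)-F(\zeta)\big)$. By Lemma \ref{lem:J}.i this is at most $4J_{D\setminus\Sigma}(\frac12K_0b_\Sigma,g)$, and we conclude by subadditivity.
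\end{proof}

\subsection{Open Circuits}

Given a scale $r\ge2$ and a grid point $x$, let $U_x=B_{r/2}(x)$. Let $\cO_x$ be the event that $B_{2r}(x)\setminus B_r(x)$ contains an open circuit surrounding $B_r(x)$. On $\cO_x$ we write $\Gamma_x$ for the innermost such circuit.

\begin{proposition}\label{prop:circuit}
Let $B_{3r}(x)\subset D$.
\begin{enumerate}[i.]
\item If $0\le g\le H$ vanishes on $B_{3r}(x)$, then
\[
\bP_{D,g}(\Gamma_x\lra\gh\mid\cO_x)\ge\tanh\big(cJ_D(H\one_{U_x},g)\big).
\]
\item If $B_{3r}(x')\subset D$ and $|x-x'|\ge6r$, then
\[
\bP_D(\Gamma_x\lra\Gamma_{x'}\text{ in }D\mid\cO_x\cap\cO_{x'})\ge\tanh\big(cJ_D(U_x,U_{x'})\big).
\]
The same bound holds for the measure on a larger domain, conditioned on the configuration outside $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove ii. Each vertex of a circuit has exactly one edge which is not on the circuit. Call the vertex \emph{outer} if this edge lies outside the circuit. Let $\Sigma$ and $\Sigma'$ be the sets of vertices on or inside $\Gamma_x$ and $\Gamma_{x'}$.

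The position of an innermost circuit is determined by the edges on and inside it. We condition on the two circuits, on these edges, and on $a$ at all vertices of $\Sigma\cup\Sigma'$ which are not outer. Every revealed closed edge then has both its absolute values fixed, so its weight is a constant. What remains is a ferromagnet in which each circuit carries a single sign, $\sigma$ or $\sigma'$, and has the weight $\prod2\sinh(2a_ya_z)$ over its edges.

The function $u^{-1}\sinh u$ is increasing. By comparison we may therefore replace the weight of the circuits by $\prod a_y^2$, the product being over outer vertices. We may also remove all edges leaving $D$ and all edges outside the circuits which join two outer vertices. This only lowers the probability of a connection in $D$, and that probability is now the expectation of $\sigma\sigma'$.

Each remaining outer vertex $y$ of $\Gamma_x$ interacts with a single vertex $z\in D':=D\setminus(\Sigma\cup\Sigma')$. Let $\Lambda$ be the logarithmic moment generating function of $2a$ under the probability measure proportional to $a^2\mathsf p(\mathrm{d}a)$ on $(0,\infty)$. Integrating out $a_y$ adds the term
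\[
\Lambda(\sigma\phi_z)=\tfrac12\big(\Lambda(\phi_z)+\Lambda(-\phi_z)\big)+\tfrac\sigma2\big(\Lambda(\phi_z)-\Lambda(-\phi_z)\big)
\]
to the exponent. The function $\Lambda$ is convex and increasing, and $\Lambda'(0)\ge c$ because $\mathsf p$ converges to a Gaussian measure as $\ee\to0$. So the first term is even and increasing in $|\phi_z|$. The coefficient of $\sigma$ is odd, with derivative at least $c/2$. By Griffiths' inequality the expectation of $\sigma\sigma'$ decreases if we replace the whole term by $\frac c2\sigma\phi_z$. We do the same on $\Gamma_{x'}$. Thus the conditional probability of a connection is at least
\[
\tanh J_{D'}(c\,b_\Sigma,c\,b_{\Sigma'}).
\]
By subadditivity and two applications of Lemma \ref{lem:cut},
\[
J_D(U_x,U_{x'})\le K_0J_{D\setminus\Sigma}(b_\Sigma,H\one_{U_{x'}})\le K_0^2J_{D'}(b_\Sigma,b_{\Sigma'})\le CJ_{D'}(c\,b_\Sigma,c\,b_{\Sigma'}).
\]
This proves ii. The proof of i.\ is the same, with $\sigma'$ the sign of the ghost and a single application of Lemma \ref{lem:cut}.
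\end{proof}

\subsection{Two Blocks}

For a function $F$ of the field let
\[
[F]=\sup\big\{|F(\zeta)-F(\zeta')|:\|\zeta-\zeta'\|_\infty\le K_*\big\}.
\]
By the triangle inequality, $|F(\zeta)-F(\zeta')|\le[F]\,(1+\|\zeta-\zeta'\|_\infty/K_*)$ for all $\zeta$ and $\zeta'$.

\begin{proposition}\label{prop:blocks}
Let $A,B\subset D\subset\TT_L$ be disjoint and not adjacent. Let $A'$ and $B'$ be their sets of neighbors in $D'=D\setminus(A\cup B)$. There is $\varrho=1-\exp(-8J_{D'}(A',B'))+o(1)$ such that, for every field $g$ and $\nu=\nu_{D,g}$, the following hold.
\begin{enumerate}[i.]
\item If $F$ depends only on $\phi|_B$, then $\big[\nu(F\mid\phi|_A)\big]\le\varrho\,[F]$.
\item For every $F\in L^2(\nu)$,
\[
(1-\varrho)\Var_\nu F\le\nu\big(\Var(F\mid\phi|_A)\big)+\nu\big(\Var(F\mid\phi|_B)\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $J=J_{D'}(A',B')$. Let $\|\zeta-\zeta'\|_\infty\le K_*$, and let $\pi$ and $\pi'$ be the laws of $\phi|_B$ given $\phi|_A=\zeta$ and $\phi|_A=\zeta'$. Up to a constant,
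\[
\log\frac{\mathrm{d}\pi'}{\mathrm{d}\pi}(\eta)=\log\frac{Z_{D'}(g+b[\zeta']+b[\eta])}{Z_{D'}(g+b[\zeta]+b[\eta])} .
\]
Suppose $\eta\le\eta'\le\eta+K_*$. Then the increment of $\log Z_{D'}(g+b[\zeta]+b[\cdot])$ from $\eta$ to $\eta'$ is increasing in $\zeta$. Comparing with $\zeta\wedge\zeta'$ and $\zeta\vee\zeta'$ and using Lemma \ref{lem:J}.i, we see that the logarithm of the density changes by at most $4J$ between $\eta$ and $\eta'$. Passing through $\eta\wedge\eta'$, it oscillates by at most $8J$ on any set of diameter $K_*$.

By \eqref{eq:crude}, one such set has probability $1-o(1)$ under both $\pi$ and $\pi'$. So the total variation distance is at most $1-e^{-8J}+o(1)$. Again by \eqref{eq:crude}, every coupling $(\eta,\eta')$ of $\pi$ and $\pi'$ satisfies $\EE\|\eta-\eta'\|_\infty=o(1)K_*$. With a maximal coupling we obtain
\[
|\pi(F)-\pi'(F)|\le[F]\;\EE\Big(\one_{\eta\ne\eta'}+\frac{\|\eta-\eta'\|_\infty}{K_*}\Big)\le\varrho\,[F],
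\]
which is i.

Let $\Pi_A$ and $\Pi_B$ be the two conditional expectations on the centered functions in $L^2(\nu)$. By i.\ and its symmetric version, $\|(\Pi_B\Pi_A\Pi_B)^nF\|_{L^2}\le C_F\varrho^{2n}$ for bounded $F$. The operator is self-adjoint and bounded functions are dense, so $\|\Pi_A\Pi_B\|\le\varrho$. Hence $\|\Pi_A+\Pi_B\|\le1+\varrho$, which is ii.
\end{proof}

\section{Crossing Estimates}\label{s:crossing}

In this section we bound
\[
\cJ(\ell)=J_{\TT_L}\big(B_\ell,\ \TT_L\setminus B_{4\ell}\big),\qquad\ell\le L/16,
\]
uniformly over scales and over $\mu>\mu_c$. The scales are classified by the behavior of
\[
s(\rho)=\nu_{[0,\rho]^2}\big(M_{[0,\rho]^2}^2\big).
\]
Griffiths' inequality and Propositions \ref{prop:UV} and \ref{prop:skeleton} give
\begin{equation}\label{eq:s}
c\le s(1),\qquad s(2)\le C,\qquad4s(\rho)\le s(2\rho),\qquad s(\rho)\le\rho^2\chi^\ee_\rho .
\end{equation}

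\subsection{Good Scales}

\begin{definition}
Let $r\ge2$ be a scale, $S>0$ and $D=[-2^{15}r,2^{15}r]\times[0,r]$. Let $\mathcal C$ be the event that the vertices connected in $D$ both to $\{x_1\le-16r\}$ and to $\{x_1\ge16r\}$ have total mass at least $\sqrt S$. We say that $r$ is \emph{$S$-good} if $\bP_D(\mathcal C)\ge c_1$, and \emph{good} if this holds for some $S>0$.
\end{definition}

Here $c_1$ is a small constant, for which Lemma \ref{lem:second} and Proposition \ref{prop:growth} hold. The event $\mathcal C$ is increasing.

\begin{lemma}\label{lem:second}
Let $D$ be a rectangle and $I,I'\subset D$, with $\nu_D(M_IM_{I'})\ge\delta\,\nu_D(M_D^2)$. Then with $\bP_D$-probability at least $\delta^2/12$, the clusters meeting both $I$ and $I'$ have total mass at least $\big(\delta\nu_D(M_D^2)/2\big)^{1/2}$. In particular the scale $2$ is $c$-good.
\end{lemma}

\begin{proof}
Let $Y$ be the sum of the squared masses of these clusters. Averaging over the signs gives $\bE Y\ge\nu_D(M_IM_{I'})$ and $\bE Y^2\le\nu_D(M_D^4)\le3\nu_D(M_D^2)^2$. The first claim follows from the Paley--Zygmund inequality. For $r=2$, take for $I$ and $I'$ unit squares beyond the lines $x_1=\mp32$. Then $\nu_D(M_IM_{I'})\ge\langle\one_I,\sR_{2T_0}\one_{I'}\rangle\ge c$ and $\nu_D(M_D^2)\le C$.
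\end{proof}

For a given scale $r$ we write $Q_x=B_{2^{16}r}(x)$.

\begin{lemma}\label{lem:ring}
Let $r$ be $S$-good and $Q_x\subset D$. Then $\bP_{Q_x}(\cO_x)\ge c$. If $0\le g\le H$ vanishes on $B_{4r}(x)$, then
\begin{equation}\label{eq:ring}
c\tanh\big(cJ_D(H\one_{U_x},g)\big)\le\bP_{D,g}\big(B_{3r}(x)\lra\gh\big)\le CS^{-1/2}\,\nu_{D,g}(M_{Q_x}).
\end{equation}
If $A\subset D$ is disjoint from $B_{4r}(x)$, then
\begin{equation}\label{eq:ringlin}
\nu_{D,H\one_{U_x}}(M_A)\le CS^{-1/2}\,\nu_D(M_AM_{Q_x}).
\end{equation}
\end{lemma}

\begin{proof}
Take the event $\mathcal C$ shifted to the heights $[r,2r]$ above $x$, together with its three rotations about $x$. By comparison and positive association, all four occur with probability at least $c_1^4$, and then $\cO_x$ holds. The first inequality in \eqref{eq:ring} now follows from Proposition \ref{prop:circuit}.i.

Using the heights $[3r,4r]$ instead, we get with probability at least $c_1^4$ a \emph{massive ring}. By this we mean an open circuit in $B_{4r}(x)$ surrounding $B_{3r}(x)$, whose cluster in $Q_x$ has mass at least $\sqrt S$. A path from $B_{3r}(x)$ to $\gh$ must meet this circuit. Since $\nu_{D,g}(M_{Q_x})$ is the expected mass in $Q_x$ of the cluster of $\gh$, positive association gives the second inequality in \eqref{eq:ring}. For \eqref{eq:ringlin}, take $g=\eta\one_A$, let $\eta\downarrow0$ and use \eqref{eq:lin}.
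\end{proof}

The assumption $\mu>\mu_c$ enters the crossing estimates through the following lemma.

\begin{lemma}\label{lem:Peierls}
For every $\kappa\ge1$ there is $\delta(\kappa)>0$ with the following property. If $\mu>\mu_c$ and $R\ge1$, there are no events $(E_y)_{y\in R\ZZ^2}$ such that
\begin{enumerate}[i.]
\item $E_y$ is determined by the configuration in $B_{\kappa R}(y)$, and on every large torus it has conditional probability at least $1-\delta(\kappa)$ given the configuration outside this square;
\item if $E_y$ holds at every point of a nearest neighbor path from $y_0$ to $y_1$, then $B_{\kappa R}(y_0)\lra B_{\kappa R}(y_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that such events exist. We work in a square of side $L'/2$ inside a large torus $\TT_{L'}$. By \cite{LSS97}, if $\delta(\kappa)$ is small, the events dominate a site percolation in which any two points of the square are connected with probability at least $1/2$. So for distant $y_0$ and $y_1$ there are $x_i\in B_{\kappa R}(y_i)$ such that $B_6(x_0)\lra B_6(x_1)$ with probability at least $c_\kappa R^{-4}$. Add massive rings on the scale $2$ around both points. Positive association gives $\nu_{\TT_{L'}}(M_{Q_{x_0}}M_{Q_{x_1}})\ge c_\kappa R^{-4}$. Summing over $y_0$ and $y_1$ we find $\chi^\ee_{L'}\ge c_\kappa R^{-8}L'^2$. If $L'$ is large and then $\ee$ is small, this contradicts $\chi^\ee_{L'}\to\chi_{L'}(\mu)\le\chi(\mu)<\infty$.
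\end{proof}

We call a scale $\rho$ \emph{active} if $\rho=1$ or $s(2\rho)\ge5s(\rho)$.

\begin{proposition}\label{prop:growth}
There is a constant $C_1$ such that, if $\mu>\mu_c$ and $\rho$ is active, then some scale $r\in[2\rho,C_1\rho]$ is $S$-good with $S=c\,s(2\rho)$.
\end{proposition}

\begin{proof}
For $\rho=1$ this is Lemma \ref{lem:second}. Otherwise let $D_\alpha=[-\alpha,\alpha]\times[0,\beta]$ and $s_\beta(\alpha)=\nu_{D_\alpha}(M_{D_\alpha}^2)$. We pass from the square of side $\rho$ to the square of side $2\rho$ by doubling one side at a time, and select the last doubling which increases the variance by a factor at least $\sqrt5$. This gives $\beta\in\{\rho,2\rho\}$ with
\[
s_\beta(\rho)\ge\sqrt5\,s_\beta(\rho/2),\qquad s_\beta(\rho)\ge s(2\rho)/\sqrt5 .
\]
Let $\alpha\ge\rho$ be a scale which maximizes $s_\beta(\alpha)/\alpha^3$. Since $s_\beta(\alpha)\le C\alpha^2\rho^2$, it exists and $\alpha\le C\rho^5$. Put $s_0=s_\beta(\alpha)$. Then
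\[
s_0\ge\sqrt5\,s_\beta(\alpha/2),\qquad s_\beta(2^j\alpha)\le8^js_0\ \ (j\ge0),\qquad s_0\ge s(2\rho)/\sqrt5 .
\]

\emph{Step 1: two separated slices are correlated.} By Lemma \ref{lem:reflect}.i, the covariance between the two halves of $D_\alpha$ is at least $\frac14(1-2/\sqrt5)s_0\ge s_0/40$. Let $d=2^{-10}\alpha$ and $N_j=M_{[jd,(j+1)d]\times[0,\beta]}$. By translation and Griffiths' inequality, $\nu_{D_\alpha}(N_0^2)\le\nu_{D_{2\alpha}}(N_j^2)$ for $0\le j<2^{10}$. Therefore
\[
\nu_{D_\alpha}(N_{-1}N_0)\le\nu_{D_\alpha}(N_0^2)\le2^{-10}s_\beta(2\alpha)\le s_0/128 .
\]
So two slices separated by a gap of at least $d$ have covariance at least $cs_0$ in $D_\alpha$.

\emph{Step 2: the gap can be doubled.} Suppose that two slices with gap $kd$ have covariance at least $cs_0$ in $D_{\alpha'}$, where $\alpha'\le2^{15}\alpha$. After a translation and an enlargement of the domain, $\nu_{D_{2\alpha'}}(N_{-1}N_k)\ge cs_0$. Reflection positivity gives
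\[
\nu_{D_{2\alpha'}}(N_{-1}N_k)^2\le\nu_{D_{2\alpha'}}(N_{-1}N_0)\;\nu_{D_{2\alpha'}}(N_{-k-1}N_k).
\]
The first factor on the right is at most $s_\beta(2\alpha')\le Cs_0$. So two symmetric slices with gap $2kd$ have covariance at least $c's_0$ in $D_{2\alpha'}$. After $16$ such steps the gap is at least $64\alpha$ and the domain is $D_{2^{16}\alpha}$. By Lemma \ref{lem:second} and comparison, $r=2\alpha$ is $cs_0$-good.

\emph{Step 3: $r\le C_1\rho$.} The crossing found in Step 2 lies in a rectangle of height $\beta$. The rectangle of height $r$ contains $r/\beta$ disjoint copies of it, so by comparison it is crossed with probability at least $1-(1-c)^{r/\beta}$. Hence $\bP_{Q_x}(\cO_x)\ge1-4(1-c)^{r/\beta}$. The circuits at neighboring points of $\frac32r\ZZ^2$ intersect. If $r/\beta$ were larger than a suitable constant, the events $\cO_x$ would contradict Lemma \ref{lem:Peierls}.
\end{proof}

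\subsection{A Large Coupling Creates Order}

\begin{proposition}\label{prop:bounded}
There is a constant $K_1$ such that for every $K_2$ there is $J_{\max}<\infty$ with the following property. If $\mu>\mu_c$, $r$ is good and $\ell$ is a scale with $K_1r\le\ell\le K_2r$, then $\cJ(\ell)\le J_{\max}$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:cut} with $\Sigma=\TT_L\setminus B_{3\ell}$ gives $\cJ(\ell)\le K_0J_{B_{3\ell}}(H\one_{B_\ell},b_\Sigma)$. Cover the two supports by squares $U_x$ with $x\in r\ZZ^2$. By subadditivity there are $x,x'$ with $|x-x'|\ge\ell$ and
\[
J_{B_{4\ell}}(U_x,U_{x'})\ge J_1:=c\,K_2^{-3}\cJ(\ell).
\]
By symmetry we may take $x=0$ and $x'=(v_1,v_2)$, with $\ell\le v_1\le5\ell$, $0\le v_2\le5\ell$ and the domain $B_{6\ell}$. Let $1\le j<\ell/r$. We apply Lemma \ref{lem:J}.iii to the horizontal line at height $v_2/2$ (if $v_2>0$), and then to the vertical line at $(v_1+jr)/2$. Each time we first enlarge the domain to make it symmetric. This gives
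\begin{equation}\label{eq:axes}
J_{B_{16\ell}}(U_0,U_{jre})\ge J_1\qquad\text{for }1\le j<\ell/r,
\end{equation}
first for $e=(1,0)$ and then, by symmetry, for all four unit vectors $e$.

Call the points of $2^{18}r\ZZ^2$ \emph{sites}, and call a site $x$ \emph{occupied} if $\cO_x$ holds. For $y\in\frac\ell2\ZZ^2$, the block $y+[0,\ell)^2$ contains $k\times k$ sites, where $k=2^{-18}\ell/r$. Let $E_y$ be the event that in this block
\begin{enumerate}[(a)]
\item each quarter contains an occupied site, and any two rows have a column in which both their sites are occupied;
\item for any two occupied sites $x,x'$ in the same row or column, $\Gamma_x\lra\Gamma_{x'}$ in $B_{16\ell}(x)$.
\end{enumerate}
On $E_y$ all circuits $\Gamma_x$ of the block belong to one cluster. Neighboring blocks share a quarter, so condition ii.\ of Lemma \ref{lem:Peierls} holds with $R=\ell/2$ and $\kappa=36$.

Condition on the configuration outside $B_{18\ell}(y)$. The squares $Q_x$ at different sites are disjoint. By comparison and Lemma \ref{lem:ring}, the occupied sites therefore dominate independent sites of density $c$. So (a) fails with probability at most $Ck^2e^{-ck}$, which is less than $\delta(36)/2$ if $K_1$ is large. By Proposition \ref{prop:circuit}.ii and \eqref{eq:axes}, (b) fails with probability at most $k^4(1-\tanh(cJ_1))$. By Lemma \ref{lem:Peierls} this must exceed $\delta(36)/2$. Since $k\le K_2$, this bounds $J_1$, and hence $\cJ(\ell)$, in terms of $K_2$.
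\end{proof}

\subsection{Slow Growth Creates Decay}

The next proposition does not assume $\mu>\mu_c$.

\begin{proposition}\label{prop:decay}
There are constants $K_3$ and $c_2$ with the following property. Let $r$ be $S$-good, let $K\ge K_3$ be a scale, and assume that $s(8Kr)\le c_2K^3S$. Then
\[
\mm(R):=S^{-1/2}\,\nu_{\TT_L,\,H\one_{\TT_L\setminus B_R}}(M_{Q_0})\le C\,2^{-R/(2Kr)}+o(1)\qquad\text{for }3Kr\le R\le L/2 .
\]
\end{proposition}

\begin{proof}
By translation and Griffiths' inequality, for $|y|\le Kr$,
\[
\nu_{B_{3Kr}}(M_{Q_0}M_{B_{3Kr}})\le\nu_{B_{4Kr}}(M_{Q_y}M_{B_{4Kr}}).
\]
Summing over $y\in r\ZZ^2$ shows that the left hand side is at most $CK^{-2}s(8Kr)$. Hence there is an integer $k\in[K,2K]$ such that the set $\partial_k=\{x\in r\ZZ^2:|x|=kr\}$ satisfies
\[
\sum_{x\in\partial_k}\nu_{B_{3Kr}}(M_{Q_0}M_{Q_x})\le CK^{-3}s(8Kr)\le Cc_2S .
\]
By \eqref{eq:ringlin},
\begin{equation}\label{eq:phi}
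S^{-1/2}\sum_{x\in\partial_k}\nu_{B_{3Kr},H\one_{U_x}}(M_{Q_0})\le Cc_2 .
\end{equation}

Let $g=H\one_{\TT_L\setminus B_R}$, and let $\mathsf C$ be the cluster of $\gh$ under $\bP_{\TT_L,g}$. The two choices of sign on $\mathsf C$ couple $\nu_{\TT_L,g}$ and $\nu_{\TT_L,-g}$ with difference $2a\one_{\mathsf C}$. We take conditional expectations of $M_{Q_0}$ given each field outside $B_{kr}$ and apply \eqref{eq:DSS}. This gives
\[
\nu_{\TT_L,g}(M_{Q_0})\le\bE\ \nu_{B_{kr},\,b[a\one_{\mathsf C}]}(M_{Q_0}).
\]
The field $b[a\one_{\mathsf C}]$ is at most $H\|a\|_\infty/K_*$. It is supported in those squares $U_x$, $x\in\partial_k$, for which $B_{3r}(x)\lra\gh$. By \eqref{eq:crude} we have $\bE\|a\|_\infty/K_*=o(1)$. Subadditivity and \eqref{eq:phi} therefore give
\[
\mm(R)\le Cc_2\max_{x\in\partial_k}\bP_{\TT_L,g}\big(B_{3r}(x)\lra\gh\big)+o(1).
\]
The field $g$ vanishes on $B_{R-2Kr}(x)$. So by \eqref{eq:ring} and Griffiths' inequality, each of these probabilities is at most $1\wedge C\mm(R-2Kr)$. For $c_2$ small we obtain
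\[
\mm(R)\le\tfrac12\big(1\wedge\mm(R-2Kr)\big)+o(1),
\]
and the claim follows by iteration.
\end{proof}

We now combine the three propositions.

\begin{theorem}\label{thm:J}
There are constants $\ell_0$, $c$ and $C$ such that the following holds for $\mu_c<\mu\le\mu_c+1$, with $\ell_*=C\chi(\mu)^C$. For all scales $\ell_0\le\ell\le L/16$,
\[
\cJ(\ell)\le Ce^{-c\ell/\ell_*}+o(1).
\]
\end{theorem}

\begin{proof}
Let $\rho$ be active, and let $r$ and $S$ be given by Proposition \ref{prop:growth}. If no scale in $(\rho,8KC_1\rho]$ is active, then
\[
s(8Kr)\le(4KC_1)^{\log_25}\,s(2\rho)\le CK^{\log_25}S .
\]
Since $\log_25<3$, we can fix a constant $K$ for which this implies the hypothesis of Proposition \ref{prop:decay}. Let $\rho_*$ be the first active scale which is followed by such a run of inactive scales. Below $\rho_*$, consecutive active scales have bounded ratio.

By \eqref{eq:s}, the quantity $s(\rho)/\rho^2$ is non-decreasing, starts above $c$ and is at most $\chi(\mu)+o(1)$. It grows by a factor $5/4$ at each active scale $\rho>1$. Hence $\rho_*\le C\chi(\mu)^C=:\ell_*$.

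Let $r$ be the good scale attached to $\rho_*$, and let $\ell\ge C_2\rho_*$ for a large constant $C_2$. Cover $B_\ell$ by $C(\ell/r)^2$ squares $U_x$. By \eqref{eq:ring} and Proposition \ref{prop:decay}, each of them satisfies
\[
\tanh\big(cJ_{\TT_L}(U_x,\TT_L\setminus B_{4\ell})\big)\le C\mm(2\ell)\le C2^{-\ell/(Kr)}+o(1).
\]
The right hand side is less than $1/2$ if $C_2$ is large. Subadditivity then gives $\cJ(\ell)\le Ce^{-c\ell/\rho_*}+o(1)$.

Finally let $\ell_0:=K_1C_1\le\ell\le C_2\rho_*$, and take the largest active scale $\rho\le\rho_*\wedge(\ell/\ell_0)$. The good scale $r$ attached to it satisfies $K_1r\le\ell\le Cr$. Proposition \ref{prop:bounded} gives $\cJ(\ell)\le C$.
\end{proof}

\section{Relaxation of the Critical \texorpdfstring{$\Phi^4_2$}{Phi42}}\label{s:gap}

In this section we pass to the continuum. We first bound the critical correlations and then the spectral gap. We use repeatedly that for fixed $L$ the measure \eqref{eq:measure} and its moments depend continuously on $\mu$.

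\subsection{Critical Correlations}

\begin{proposition}\label{prop:critical}
There is $\eta\in(0,1]$ such that for every $L$ and $x\in\TT_L\cap\ZZ^2$
\[
\int\phi(\one_{B_1})\,\phi(\one_{B_1(x)})\dd\nu_{L,\mu_c,0}\le C(1+|x|)^{-\eta}.
\]
Moreover $cL\le\chi_L(\mu_c)\le CL^{2-\eta}$. In particular $\chi(\mu_c)=\infty$.
\end{proposition}

\begin{proof}
Let $\mu>\mu_c$, and let $F_R$ be the conditional expectation of $M_{B_1}$ under $\nu_{\TT_L}$ given the field outside $B_R$. For $R\ge4$, Theorem \ref{thm:down} gives $[F_R]\le C$. Apply Proposition \ref{prop:blocks}.i with $B=B_{R+1}$ and $A=\TT_L\setminus B_{16R}$. For scales $\ell_0\le R\le L/64$ the coupling is at most $\cJ(2R)\le C$, so $[F_{16R}]\le(1-c)[F_R]$. Iterating, we find a scale $R$ with $c|x|\le R\le|x|/2$ and $[F_R]\le C|x|^{-\eta}$, provided $|x|$ is large.

Since $F_R(0)=0$, we have $|F_R|\le[F_R](1+\|\phi\|_\infty/K_*)$. With \eqref{eq:crude} this gives
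\[
\nu_{\TT_L}(M_{B_1}M_{B_1(x)})=\nu_{\TT_L}(F_RM_{B_1(x)})\le C|x|^{-\eta}.
\]
Let $\ee\to0$ and then $\mu\downarrow\mu_c$. This proves the first claim, and the upper bound on $\chi_L$ follows by summation.

For the lower bound it suffices, by \eqref{eq:s}, to consider $L=16K$ with $K\ge K_3$. Suppose that $\chi_L(\mu_c)<c_3L$ for a small constant $c_3$. Then the same holds for some $\mu<\mu_c$. By \eqref{eq:s} and Lemma \ref{lem:second}, the hypothesis of Proposition \ref{prop:decay} holds at this $\mu$ with $r=2$. So $\mm$ decays exponentially on every larger torus $\TT_{L'}$. Condition on the field outside $B_{2R}$, where $R$ is of order $|x|/4$. By subadditivity the conditional expectation of $M_{Q_0}$ is at most $C\mm(R)(1+\|\phi\|_\infty/K_*)$ in absolute value. Hence
\[
\nu_{\TT_{L'}}(M_{Q_0}M_{Q_x})\le C_Ke^{-c|x|/K}+o(1).
\]
Summing over $x$ and letting $\ee\to0$ bounds $\chi_{L'}(\mu)$ uniformly in $L'$. This contradicts $\mu<\mu_c$.
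\end{proof}

\subsection{Convergence Rate}

Let $\mathsf P(\ell)$ be the smallest constant such that
\begin{equation}\label{eq:PI}
\Var_{\nu_{D,g}}F\le\mathsf P(\ell)\,\nu_{D,g}\big(\|\nabla F\|_{L^2}^2\big)
\end{equation}
for all smooth $F$, all fields $g$, and all domains $D\subset\TT_L$ contained in a square of side $\ell$. Thus $\mathsf P(L)$ covers the whole torus. The following lemma is the argument of \cite{BD24a,CE22}.

\begin{lemma}\label{lem:base}
For each $\ell$, the constant $\mathsf P(\ell)$ is bounded uniformly in $\ee$, $L$ and $\mu$.
\end{lemma}

\begin{proof}
The conditional covariance in Section \ref{s:loc} has non-negative entries bounded by those of $G_t$. So its operator norm is at most $\|G_t1\|_\infty$. By comparison with a torus of size at most $4\ell$, this is at most $C\ell^2$ for all $t$. For $t\ge T_0$ it is at most $t^{-1}+Ct^{-2}\log t$ by Proposition \ref{prop:skeleton}. Now \eqref{eq:locvar} and the Cauchy--Schwarz inequality give, for $t\ge T_0$,
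\[
\Var F\le\exp\Big(\int_0^t\|G_s1\|_\infty\dd s\Big)\,\EE\Var_tF\le C_\ell\,t\;\EE\Var_tF .
\]
For large $t$ the conditional law is uniformly log-concave with constant $t-C\log\ee^{-1}$. We apply the Brascamp--Lieb inequality and let $t\to\infty$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $\lambda>0$ there are $c>0$ and $z<\infty$ such that
\[
\gap_L(\mu,h)\ge c\,\big(L\wedge\chi(\mu)\big)^{-z}
\]
for all $L\in\{1,2,4,\ldots\}$, all $\mu\in[\mu_c,\mu_c+1]$ and all $h\in\RR$.
\end{theorem}

\begin{proof}
Let $\mu>\mu_c$. We may assume that $\ell_*$ is larger than any given constant. We use the recursion of \cite{BCC02}.

Let $D\subset[0,\ell]^2$ with $\ell\le3L/4$, and let $k\ge1$. For $1\le i\le k$ put
\[
p_i=\frac\ell4+\frac{i\ell}{2k},\qquad A_i=D\cap\{x_1<p_{i}-\tfrac{\ell}{2k}\},\qquad B^i=D\cap\{x_1\ge p_i\}.
\]
The sets $D\setminus A_i$ and $D\setminus B^i$ have width at most $3\ell/4$, and their overlaps are disjoint for different $i$. Let $\ell'$ be a scale in $[\ell/(64k),\ell/(32k)]$, and suppose $\ell'\ge\ell_0$. Cover the neighbors of $A_i$ by $Ck$ squares of side $2\ell'$. By Lemma \ref{lem:J} and Theorem \ref{thm:J}, the coupling in Proposition \ref{prop:blocks} is at most
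\[
Ck\,\cJ(\ell')\le J_k+o(1),\qquad J_k:=Ck\,e^{-c\ell/(k\ell_*)} .
\]
We apply Proposition \ref{prop:blocks}.ii and average over $i$. Then we repeat the argument in the vertical direction for each of the resulting domains. The conditional laws are again of the form $\nu_{D',g'}$, so
\[
\mathsf P(\ell)\le\big(1+o(1)\big)\Big(1+\frac1k\Big)^2e^{16J_k}\;\mathsf P(3\ell/4).
\]
For $64\ell_0\le\ell\le\ell_*$ we take $k=1$, and the factor is at most $C$. For $\ell>\ell_*$ we take $k=\lceil(\ell/\ell_*)^{1/2}\rceil$, and the factor is at most $1+C/k$. The product of the latter factors along a geometric sequence of values of $\ell$ is bounded.

To pass from the whole torus to squares of side $3L/4$, use Proposition \ref{prop:blocks}.ii with $A=\{0\le x_1<L/4\}$ and $B=\{L/2\le x_1<3L/4\}$, and then with the corresponding sets in the other direction. For $L$ larger than a constant this costs a constant factor. Starting the recursion from Lemma \ref{lem:base}, we conclude that
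\[
\limsup_{\ee\to0}\mathsf P(L)\le C(L\wedge\ell_*)^{C}\le C\big(L\wedge\chi(\mu)\big)^z .
\]

We apply \eqref{eq:PI} with $D=\TT_L$, $g=h$ and a smooth bounded cylindrical function $F$, and let $\ee\to0$. Proposition \ref{prop:UV} gives
\[
\Var_{\nu_{L,\mu,h}}F\le C\big(L\wedge\chi(\mu)\big)^z\int\|DF\|_{L^2}^2\dd\nu_{L,\mu,h}.
\]
Letting $\mu\downarrow\mu_c$ gives the same inequality at $\mu_c$ with the constant $CL^z$, and $\chi(\mu_c)=\infty$ by Proposition \ref{prop:critical}. By \cite{RZZ17}, the solution of \eqref{eq:SQE} is the Markov process associated with the closure of the form $\int\|DF\|_{L^2}^2\dd\nu_{L,\mu,h}$ on cylindrical functions. The Poincar\'e inequality is therefore the claimed bound on the gap.
\end{proof}

\begin{corollary}\label{cor:main}
For every $\lambda>0$ there are $c,C>0$ and $z<\infty$ such that
\[
cL^{-z}\le\gap_L(\mu_c,0)\le CL^{-1}\qquad\text{for all }L\in\{1,2,4,\ldots\},
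\]
and
\[
c\,\chi(\mu)^{-z}\le\inf_L\gap_L(\mu,0)\le\chi(\mu)^{-1}\qquad\text{for all }\mu\in(\mu_c,\mu_c+1].
\]
\end{corollary}

\begin{proof}
The lower bounds are Theorem \ref{thm:main}. The test function $F(\phi)=\phi(1)$ shows that $\gap_L(\mu,0)\le1/\chi_L(\mu)$. The upper bounds follow from this and Proposition \ref{prop:critical}.
\end{proof}

\appendix

\section{Stability and Convergence}\label{app:A}

\begin{proof}[Proof of Proposition \ref{prop:UV}]
We follow the classical arguments of Nelson and of Guerra, Rosen and Simon (see \cite{GRS75,Si74}). They use the lattice only through its heat kernel.

Let $\gamma$ be the Gaussian measure on the lattice torus with covariance $\mathsf G=(1-\Delta)^{-1}$. The difference $\mathsf G(x,x)-c_\ee$ is bounded and converges as $\ee\to0$. Hence $\nu_{\TT_L,u}\propto e^{-V_u}\gamma$ for a constant field $u$, where $V_u$ is the integral of a quartic polynomial, Wick ordered with respect to $\gamma$. This polynomial has leading coefficient $\lambda/4$, linear coefficient $-u$, bounded quadratic coefficient, and no other terms. By Jensen's inequality $\gamma(e^{-V_0})\ge1$.

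Removing the edges between unit squares from the quadratic form increases the covariance. By the conditional Jensen inequality this increases $\gamma(e^{-V_u})$, provided the Wick ordering is adapted to the new covariance. The expectation then factorizes, so we may consider one unit square with the Neumann heat kernel $p^N$. We have $p^N_w\le C(1+1/w)$. So the covariance is bounded in every $L^q$, $q<\infty$, uniformly in $\ee$.

For $0<\tau<1/2$, let $V_u^\tau$ be the conditional expectation of $V_u$ given the component of the field with covariance $\int_\tau^\infty e^{-w}p^N_w\dd w$. It is the same Wick polynomial evaluated at this component, whose variance is at most $C\log\tau^{-1}$. Therefore
\[
V_u^\tau\ge-C\big(\log^2\tau^{-1}+|u|^{4/3}\big),\qquad\|V_u-V_u^\tau\|_{L^2(\gamma)}\le C(1+|u|)\,\tau^{1/4}.
\]
The second bound follows from the Cauchy--Schwarz inequality, since the remaining covariance has $L^2$ norm at most $C\tau^{1/2}$. Take $\tau=(1+|u|)^{-4}e^{-4j}$. Hypercontractivity gives, for $j\ge1$,
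\[
\gamma\Big(V_u<-Cj^2-C(1+|u|)^{4/3}\Big)\le C\exp\big(-ce^{j/2}\big).
\]
Summing over $j$ and multiplying over the unit squares, we obtain
\begin{equation}\label{eq:stab}
\gamma(e^{-V_u})\le\exp\big(C(1+|u|)^{4/3}L^2\big).
\end{equation}
The same argument applies to multiples of $V_u$.

The function $u\mapsto\log\gamma(e^{-V_u})$ is even and convex, with derivative $L^2\nu_{\TT_L,u}(\phi_x)$. So \eqref{eq:stab} gives $\nu_{\TT_L,u}(\phi_x)\le C(1+u)^{1/3}$ for $u\ge0$. Griffiths' inequality extends this to all $D$ and $g\ge0$. For a unit square $A$, convexity gives $\log\nu_D(e^{M_A})\le\nu_{D,\one_A}(M_A)\le C$. This bounds $\nu_D(M_A^2)$ and completes the proof of ii.

For i., the local limit theorem and the uniform $L^q$ bounds show that $\mathsf G$, extended to a piecewise constant kernel, converges in every $L^q$ to the continuum covariance. Let $V_h^{(\delta)}$ be the Wick polynomial of the field mollified at the scale $\delta$. The quantity $\|V_h-V_h^{(\delta)}\|_{L^2(\gamma)}^2$ is a linear combination of integrals of powers of covariances. It therefore tends to zero when $\ee\to0$ and then $\delta\to0$. For fixed $\delta$, the variable $V_h^{(\delta)}$ converges in law jointly with the smeared field. Hence so does $V_h$. The bound \eqref{eq:stab} for multiples of $V_h$ gives uniform integrability, and i.\ follows.
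\end{proof}

\section{The Two-Point Function at Large Mass}\label{app:B}

\begin{proof}[Proof of Proposition \ref{prop:skeleton}]
Write $G=G_t$, and let $G^{(3)}$ be the operator with kernel $G(x,y)^3$. The truncated four-point function satisfies
\[
-6\lambda\,\ee^2\sum_z\prod_{i=1}^4G(x_i,z)\le u_4(x_1,x_2,x_3,x_4)\le0
\]
on every finite ferromagnetic graph, by \cite{BFS83a} and \cite{Le74}. Integration by parts then gives the following inequality between kernels:
\begin{equation}\label{eq:SD}
\mathrm{Id}\le(t-\Delta_D+q)\,G\le\mathrm{Id}+6\lambda^2G^{(3)}G,\qquad q_x=\mu+3\lambda\big(G(x,x)-c_\ee\big).
\end{equation}

\emph{Step 1: the torus.} We use the continuity argument of \cite{BFS83b}. Let $E=G-\sR_t$, and measure kernels by the $L^p$ norms of their rows. For $t\ge2$ we have
\[
\|\sR_t\|_1=1/t,\qquad\|\sR_t\|_2^2+\|\sR_t\|_3^3\le C/t,\qquad-C\log t\le\sR_t(x,x)-c_\ee\le C .
\]
Suppose that $\|E\|_\infty\le1$ and $\|E\|_1\le1/t$. Then $\|G\|_1+\|G\|_2^2+\|G\|_3^3\le C/t$ and $|q|\le C\log t$. Applying $\sR_t$ to \eqref{eq:SD} gives
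\[
\|E\|_\infty+t\|E\|_1\le C\,\frac{\log t}{t}.
\]
For $t\ge T_0$ this is strictly better than the assumption. At fixed $\ee$ the assumption holds as $t\to\infty$, so by continuity it holds for all $t\ge T_0$. By Griffiths' inequality we conclude that in every domain
\[
q\le C,\qquad\|G^{(3)}1\|_\infty\le C .
\]

\emph{Step 2: the lower bound.} If $T_0$ is large then $q\le t$, and \eqref{eq:SD} gives $(2t-\Delta_D)G\ge\mathrm{Id}$. Hence $G\ge\sR_{2t}$.

\emph{Step 3: the upper bound.} By \eqref{eq:SD} and Step 2, $G\le\sR_t+\sR_tWG$ for a non-negative kernel $W$ with
\[
(W1)_x\le C+3\lambda\big(c_\ee-\sR_{2t}(x,x)\big)_+ .
\]
Let $p^D$ be the heat kernel killed at the exit time $\tau$ of $D$, with $D$ lifted periodically to the plane if it lies in a torus. Splitting a path at its midpoint and reversing time gives $p_u(x,x)-p^D_u(x,x)\le Cu^{-1}\mathbb P_x(\tau\le u)$. Therefore
\[
c_\ee-\sR_{2t}(x,x)\le C\log t+C\int_0^\infty e^{-2tu}\,\mathbb P_x(\tau\le u)\,\frac{\mathrm{d}u}{u} .
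\]
By the Markov property, $\sR_t$ applied to $x\mapsto\mathbb P_x(\tau\le u)$ equals
\[
\EE_x\int_0^\infty e^{-tw}\one_{\{w<\tau\le w+u\}}\dd w\le u .
\]
It follows that $\|\sR_tW1\|_\infty\le Ct^{-1}\log t$, which is at most $1/2$ for large $T_0$. For $f\ge0$ we first obtain $\|Gf\|_\infty\le2\|\sR_tf\|_\infty$, and then
\[
Gf\le\sR_tf+\|\sR_tW1\|_\infty\|Gf\|_\infty\le\sR_tf+C\,\frac{\log t}{t}\,\|\sR_tf\|_\infty .\qedhere
\]
\end{proof}

\end{document}
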